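\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[H\"older coefficients in stochastic heat equations]
{Pathwise uniqueness and continuous dependence for stochastic heat equations with H\"older coefficients of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the dependence on the coefficients of mild solutions of
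$$\partial_t u=\cA u+f(u)+g(u)\dot W$$
on $\R^d$. Here $\cA$ is a divergence form operator with measurable coefficients, and the noise is white in time with a spatial covariance that behaves like $|x|^{-\beta}$, $0<\beta<\min\{2,d\}$. For the heat operator, pathwise uniqueness is known when $g$ is H\"older continuous of order $\gamma>(2+\beta)/4$. We prove that if $g$ is bounded, and bounded away from zero, and $d\ge2$, then strong existence, pathwise uniqueness and continuous dependence on $\cA$, $f$, $g$ and the initial datum hold for every $\gamma>0$. In dimension one they hold for $\gamma>(2+\beta)/(8-4\beta)$. For ordinary stochastic differential equations the corresponding statement is false for every $\gamma<\frac12$. The gain comes from the spatial roughness of the solution, which averages out the irregularity of $g$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the semilinear equation
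\begin{equation}\label{SPDE}\tag{SPDE}
\left\{
\begin{aligned}
\partial_t u(t,x)&=\cA u(t,x)+f(u(t,x))+g(u(t,x))\dot W(t,x), && t\in[0,T],\ x\in\R^d,\\
u(0,x)&=\xi(x), && x\in\R^d.
\end{aligned}\right.
\end{equation}
The operator $\cA u=\nabla\cdot(\mathbf a\nabla u)+\mathbf b\cdot\nabla u$ has bounded measurable coefficients, and $\dot W$ is a centred Gaussian noise with
$$\E\,\dot W(t,x)\dot W(s,y)=\delta(t-s)\Lambda(x-y).$$
The model case is the Riesz kernel $\Lambda(x)=|x|^{-\beta}$.

Kunze and van Neerven \cite{KvN1} proved, in the setting of UMD Banach spaces, that the solution of a semilinear parabolic equation depends continuously on all of its coefficients, provided that the nonlinearities are uniformly Lipschitz continuous. Locally Lipschitz nonlinearities are treated in \cite{KvN2}. We ask how much regularity of the noise coefficient $g$ is really needed. The main obstacle is pathwise uniqueness, without which approximate solutions cannot be expected to converge in probability.

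For scalar ordinary equations the critical H\"older exponent is $\frac12$. Pathwise uniqueness at this exponent is due to Yamada and Watanabe \cite{YW}. Barlow \cite{Bar} showed that it can fail for every $\gamma<\frac12$, even if $g$ is bounded away from zero. The exponent $\frac12$ carries over to reaction-diffusion equations with spatially regular noise; see Kunze \cite{Kun}. For rough noise the known results require more. For $\cA=\Delta$ and $\Lambda(x)\lesssim 1+|x|^{-\beta}$, Mytnik, Perkins and Sturm \cite{MPS} proved pathwise uniqueness for $\gamma>(1+\beta)/2$, and Rippl and Sturm \cite{RS} improved this to
\begin{equation}\label{eq:RS}
\gamma>\frac{2+\beta}{4}.
\end{equation}
For space-time white noise in dimension one, which scales like $\beta=1$, the condition $\gamma>\frac34$ is due to Mytnik and Perkins \cite{MP}. Mueller, Mytnik and Perkins \cite{MMP} gave counterexamples for $\gamma<\frac34$, and the endpoint is treated by Li, Xiong and Yang \cite{LXY}. For nondegenerate $g$ there are results on uniqueness in law by Bass and Perkins \cite{BP} and by Han \cite{Han1,Han2}; the last paper reaches all H\"older exponents. Uniqueness in law does not give strong solutions, as Barlow's example shows.

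We prove that for nondegenerate $g$ and $d\ge2$ there is no positive critical exponent. Fix $K\ge1$, $0<\beta<\min\{2,d\}$ and $0<\gamma\le1$. Our assumptions are as follows.
\begin{enumerate}
\item[(A)] $\mathbf a$ and $\mathbf b$ are measurable, $\mathbf a$ is symmetric, $K^{-1}I\le\mathbf a\le KI$, and $|\mathbf b|\le K$.
\item[(W)] $\Lambda$ is even, $|\Lambda(x)|\le K(1+|x|^{-\beta})$, and for all $F\in C_c^\infty(\R^d)$,
$$\|F\|_H^2:=\iint F(x)F(y)\Lambda(x-y)\,dx\,dy\ge K^{-1}\int|\widehat F(z)|^2(1+|z|)^{\beta-d}\,dz.$$
\item[(F)] $|f|\le K$ and $|f(r)-f(r')|\le K|r-r'|$.
\item[(G)] $K^{-1}\le g\le K$ and $|g(r)-g(r')|\le K|r-r'|^\gamma$.
\end{enumerate}
Condition (W) holds for the Riesz kernel and for the Bessel kernel with the same singularity. Put
$$\gamma_*:=0\quad\text{if }d\ge2,\qquad \gamma_*:=\frac{2+\beta}{4(2-\beta)}\quad\text{if }d=1.$$
We write $S(t)$ for the semigroup generated by $\cA$.

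\begin{thm}\label{thm:main}
Assume {\rm(A)}, {\rm(W)}, {\rm(F)} and {\rm(G)} with $\gamma>\gamma_*$, and let $\xi:\R^d\to\R$ be bounded and measurable.
\begin{enumerate}
\item[\rm(1)] On every filtered probability space carrying the noise, \eqref{SPDE} has exactly one mild solution $u$. It is adapted to the augmented filtration of $W$.
\item[\rm(2)] There are $\lambda>0$ and $C<\infty$ with the following property. If $\tilde u$ is the solution with data $\tilde f,\tilde g,\tilde\xi$ satisfying the same assumptions, then
$$\sup_{t,x}\E|u(t,x)-\tilde u(t,x)|\le C\big(\|\xi-\tilde\xi\|_\infty+\|f-\tilde f\|_\infty+\|g-\tilde g\|_\infty^\lambda\big).$$
If $d\ge2$, one can take any $\lambda\in(0,1)$.
\item[\rm(3)] Let $\mathbf a_n,\mathbf b_n,f_n,g_n$ satisfy the assumptions with the same constants, and let $\sup_n\|\xi_n\|_\infty<\infty$. Suppose that $\mathbf a_n\to\mathbf a$, $\mathbf b_n\to\mathbf b$ and $\xi_n\to\xi$ almost everywhere, and that $f_n\to f$ and $g_n\to g$ pointwise. Then the corresponding solutions satisfy
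$$u_n-S_n(\cdot)\xi_n\to u-S(\cdot)\xi\quad\text{in }L^q(\Omega;C([0,T]\times D))$$
for all $1\le q<\infty$ and all compact sets $D\subseteq\R^d$.
\end{enumerate}
\end{thm}

To our knowledge, part (1) is new whenever $\gamma<(2+\beta)/4$, even for $\cA=\Delta$ and $f=0$. In dimension one, $\gamma_*$ is the exponent in \eqref{eq:RS} divided by $2-\beta>1$. The results of \cite{MPS,RS} allow $g$ to vanish and to grow linearly, so they are not contained in ours. We do not know whether $\gamma_*$ is optimal for $d=1$. All three parts follow from a perturbation estimate, Theorem \ref{thm:pert}, which also gives a strong convergence rate for an Euler scheme.

Here is the heuristic behind the theorem. Throughout the paper we write
$$\alpha:=1-\tfrac12\beta\in(0,1).$$
The variance of the difference $w=u-v$ of two solutions is determined by the spatial covariance of $\Sigma=g(u)-g(v)$. Although $\Sigma$ may be as large as $|w|^\gamma$, it oscillates, because $u$ fluctuates by $r^\alpha$ over distances $r$. One therefore expects its covariance at distance $r$ to be at most of order $r^{-2\alpha(1-\gamma)}\E w^2$. Then $w$ behaves like the solution of a linear equation whose noise has covariance $r^{-2+2\alpha\gamma}$. If $d\ge2$, this satisfies Dalang's condition \cite{Dal} for every $\gamma>0$.

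Regularization of an irregular drift by noise is classical; see Gy\"ongy and Pardoux \cite{GP}. Catellier and Harang \cite{CH} obtain a regularizing effect for a multiplicative stochastic heat equation by adding an irregular path to it. Here nothing is added, and the averaging takes place in space. Our proof borrows three ideas. Lemma \ref{l.feller} steers one solution towards another by shifting the noise, as in the asymptotic strong Feller method of Hairer and Mattingly \cite{HM} and the generalized couplings of Kulik and Scheutzow \cite{KS} and Han \cite{Han1}. Restarting and conditioning at dyadic times is in the spirit of L\^e's stochastic sewing \cite{Le}. The passage from order preservation to $L^1$-contractivity goes back to Crandall and Tartar \cite{CT}.

Section \ref{s.prelim} contains estimates for the heat kernel and a decomposition of the noise into spatial scales. Section \ref{s.lip} deals with Lipschitz coefficients. The perturbation estimate is proved in Section \ref{s.dep}. In Section \ref{s.appl} we deduce Theorem \ref{thm:main}, treat the Euler scheme, and discuss the hypotheses.

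We write $\|\cdot\|_q$ for the norm of $L^q(\Omega)$ and $B(y,R)$ for closed balls in $\R^d$. Constants denoted by $C$, or implied by $\lesssim$, depend only on $d,\beta,\gamma,K,T$ and on exponents that have been fixed. In Section \ref{s.dep} it is essential that they do not depend on the Lipschitz constant of $g$.

\section{The heat kernel and the noise}\label{s.prelim}

Let $p_t(x,y)$ be the kernel of $S(t)$. We use the following facts from the theory of Nash and Aronson \cite{Nash,Aro,Str}. The kernel is continuous and nonnegative, and $\int p_t(x,y)\,dy=1$. There are $C_0\ge1$ and $\nu\in(0,1]$, depending only on $d,K,T$, such that with $\Gamma_t(z):=C_0t^{-d/2}\exp(-|z|^2/(C_0t))$,
\begin{align}
p_t(x,y)&\le\Gamma_t(x-y),\label{eq:gauss}\\
|p_t(x,y)-p_{t'}(x',y)|&\le\Big(\frac{|x-x'|+\sqrt{t'-t}}{\sqrt t}\Big)^{\nu}\big(\Gamma_t(x-y)+\Gamma_{t'}(x'-y)\big)\label{eq:nash}
\end{align}
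for $0<t\le t'\le T$. Moreover, if coefficients satisfying (A) converge almost everywhere, then their kernels converge pointwise.

Let $H$ be the completion of $C_c^\infty(\R^d)$ in the norm $\|\cdot\|_H$. We regard $W$ as an $H$-cylindrical Brownian motion with respect to a filtration $(\F_t)$ satisfying the usual conditions.

A function $m:\R^d\to(0,\infty)$ is called \emph{$h$-slow} if
$$m(x)\le e^{|x-y|/\sqrt h}\,m(y),\qquad x,y\in\R^d.$$
For a bounded measurable function $X:\R^d\to L^2(\Omega)$ we write
$$X\preceq m\quad\text{if}\quad\|X(x)\|_2\le m(x)\ \text{ for all }x,$$
and we define the seminorms $N_{t,x}(X)\ge0$ by
$$N_{t,x}(X)^2:=\E\|p_t(x,\cdot)X\|_H^2=\iint p_t(x,y)p_t(x,y')\Lambda(y-y')\,\E[X(y)X(y')]\,dy\,dy'.$$

\begin{lem}\label{l.kernel}
Let $0<t\le h\le T$ and let $m$ be $h$-slow.
\begin{enumerate}
\item[\rm(1)] If $X\preceq m$, then $S(t)X\preceq(1+C\sqrt{t/h})\,m$ and
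$$\|S(t)X(x)-S(t)X(z)\|_2\lesssim\big(|x-z|/\sqrt t\big)^\nu\,(m(x)+m(z)).$$
\item[\rm(2)] Let $0<R\le1$, $0\le\mu\le d-\beta$ and $A_0,A_1\ge0$. If
$$|\E[X(y)X(y')]|\le\big(A_0^2+A_1^2\one_{\{|y-y'|\le4R\}}\big)m(y)m(y')$$
for all $y,y'$, then
$$N_{t,x}(X)\lesssim t^{(\alpha-1)/2}\big(A_0+A_1(R/\sqrt t)^{\mu/2}\big)\,m(x).$$
\end{enumerate}
\end{lem}

\begin{proof}
The function $k(z):=\Gamma_t(z)e^{|z|/\sqrt t}$ satisfies $\int k\lesssim1$ and $k\lesssim t^{-d/2}$, and we have $\Gamma_t(x-y)m(y)\le k(x-y)m(x)$. Part (1) follows from \eqref{eq:gauss}, \eqref{eq:nash} and
$$S(t)m(x)\le m(x)\Big(1+\int\Gamma_t(z)\big(e^{|z|/\sqrt h}-1\big)\,dz\Big).$$
For (2), consider the integral of $k(y)k(y')|\Lambda(y-y')|$. Over $\{|y-y'|\le r\}$, with $r\lesssim1$, it is $\lesssim t^{-d/2}r^{d-\beta}$. Over $\{|y-y'|>\sqrt t\}$ it is $\lesssim t^{-\beta/2}$. Hence the full integral is $\lesssim t^{\alpha-1}$, and the integral over $\{|y-y'|\le4R\}$ is $\lesssim t^{\alpha-1}\min\{1,R/\sqrt t\}^{d-\beta}$.
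\end{proof}

Next we split off from the noise a part that has finite range of dependence at each scale. Fix an even function $0\le\varphi\in C_c^\infty(\R^d)$ with support in $B(0,1)$ and integral one. For $c>0$ put
$$J_0F(z,r):=c\,r^{-(d+\beta+1)/2}\int\varphi\Big(\frac{x-z}{r}\Big)F(x)\,dx,\qquad(z,r)\in\R^d\times(0,1).$$
By Plancherel's theorem, $\|J_0F\|_{L^2}^2$ is a constant multiple of
$$c^2\int|\widehat F(z)|^2\int_0^1r^{d-\beta-1}|\widehat\varphi(rz)|^2\,dr\,dz,$$
and the inner integral is $\lesssim(1+|z|)^{\beta-d}$. By (W) we can fix $c$ so that $J_0$ is a contraction from $H$ to $L^2(\R^d\times(0,1))$. Then
$$J:=\big(J_0,(I-J_0^*J_0)^{1/2}\big):H\to U:=L^2(\R^d\times(0,1))\oplus H$$
is an isometry. We enlarge the probability space and the filtration by an independent $U$-cylindrical Brownian motion $W'$. This does not affect stochastic integrals with respect to $W$. The formula
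$$\widetilde W(t)V:=W(t)J^*V+W'(t)(I-JJ^*)V$$
defines a $U$-cylindrical Brownian motion with $\widetilde W(t)JF=W(t)F$. From now on we work on the enlarged space.

For $0<R\le1$ let $U_R:=L^2(\R^d\times(0,R))\subseteq U$ and
$$\G_s^R:=\F_s\vee\sigma\big(\widetilde W(t)V:\ t\in[0,T],\ V\perp U_R\big).$$
Conditioning on $\G^R_s$ thus integrates out only the noise after time $s$ on scales below $R$. We shall use three properties.
\begin{enumerate}
\item[(N1)] The increments of $\widetilde W$ after time $s$ in the directions of $U_R$ are independent of $\G_s^R$.
\item[(N2)] If $F$ is supported in $B(y,R)$, then the component of $JF$ in $U_R$ is supported in $B(y,2R)\times(0,R)$.
\item[(N3)] Let $0<r_0\le R$. There is an operator $Q$ of convolution with a bounded probability density supported in $B(0,r_0)$ such that every $\psi\in L^2(\R^d)$ determines an element $V\in U_R$ with
$$[JF,V]_U=\int F\,Q\psi\,dx,\qquad\|V\|_U^2\lesssim r_0^{\beta-d}\|\psi\|_{L^2(\R^d)}^2.$$
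\end{enumerate}
The first two are clear. For (N3), take
$$V(z,r):=\frac{2}{cr_0}\one_{(r_0/2,r_0)}(r)\,r^{(\beta+1-d)/2}\psi(z).$$
The kernel of $Q$ is then the average of $r^{-d}\varphi(\cdot/r)$ over $r\in(r_0/2,r_0)$.

\section{Semilinear equations with Lipschitz coefficients}\label{s.lip}

A \emph{field} on $[s,T]$ is a real function $X$ of $(t,\omega,x)$ that is measurable for the product of the predictable and Borel $\sigma$-algebras and satisfies
$$\tn{X}:=\sup_{t,x}\|X(t,x)\|_2<\infty.$$
We identify fields that agree almost surely at each $(t,x)$. A \emph{datum at time $s$} is an $\F_s\otimes\mathscr B(\R^d)$-measurable function $\xi$ with $\sup_x\|\xi(x)\|_2<\infty$. For fields $b$ and $\rho$ on $[s,T]$ we put
\begin{align*}
S*b(t,x)&:=\int_s^t\!\!\int p_{t-r}(x,y)b(r,y)\,dy\,dr,\\
S\diamond\rho(t,x)&:=\int_s^t\!\!\int p_{t-r}(x,y)\rho(r,y)\,W(dr,dy).
\end{align*}
The starting time $s$ will be clear from the context. The It\^o isometry reads
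\begin{equation}\label{eq:ito}
\|S\diamond\rho(t,x)\|_2^2=\int_s^tN_{t-r,x}(\rho(r))^2\,dr.
\end{equation}
Suppose that $m$ is $h$-slow, $t-s\le h$, and $b(r)\preceq m$ and $\rho(r)\preceq m$ for $r\in[s,t]$. Then Lemma \ref{l.kernel} gives
\begin{equation}\label{eq:conv}
S*b(t)\preceq C(t-s)\,m,\qquad S\diamond\rho(t)\preceq C(t-s)^{\alpha/2}m.
\end{equation}
By the Burkholder--Davis--Gundy and Minkowski inequalities, the same computation works in $L^q(\Omega)$ for $2\le q<\infty$. Let $0<\nu'<\min\{\nu,\alpha\}$. Then \eqref{eq:nash} holds with exponent $\nu'$, and $r^{\alpha-1-\nu'}$ is integrable at zero. Therefore $X=S*b+S\diamond\rho$ satisfies
\begin{equation}\label{eq:holder}
\|X(t,x)-X(t',x')\|_q\lesssim\big(|x-x'|+|t-t'|^{1/2}\big)^{\nu'}\sup_{r,y}\big(\|b(r,y)\|_q+\|\rho(r,y)\|_q\big).
\end{equation}
In particular $X$ has a version that is a field. If $b$ and $\rho$ are bounded, it has a continuous version.

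A field $u$ on $[s,T]$ is a \emph{perturbed solution with defects $(b,\rho)$} if $b$ and $\rho$ are fields and
$$u=S(\cdot-s)u(s)+S*\big(f(u)+b\big)+S\diamond\big(g(u)+\rho\big).$$
If $b=\rho=0$ we call $u$ a \emph{mild solution}. By the stochastic Fubini theorem, these properties are preserved when $s$ is replaced by a later starting time.

Suppose that $g$ is Lipschitz continuous. Picard iteration, based on \eqref{eq:conv}, gives a unique mild solution for each datum $\xi$ at time $s$. We denote it by $t\mapsto\Phi_{s,t}\xi$. Then $\Phi_{r,t}\Phi_{s,r}\xi=\Phi_{s,t}\xi$. The constant in the next lemma does not depend on $g$. The lemma is a form of the comparison principle (see \cite{Mue,ChH}); we include a proof that covers our assumptions.

\begin{lem}\label{l.L1}
If $g$ is Lipschitz continuous and $\xi,\eta$ are data at time $s$, then
$$\E|\Phi_{s,t}\xi-\Phi_{s,t}\eta|\le e^{K(t-s)}S(t-s)\E|\xi-\eta|\quad\text{on }\R^d.$$
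\end{lem}

\begin{proof}
Take $s=0$. The difference of the two solutions solves the linear equation
\begin{equation}\label{eq:lin}
w=S(\cdot)w_0+S*(c_1w)+S\diamond(c_2w)
\end{equation}
with $w_0=\xi-\eta$, where $c_1,c_2$ are bounded predictable difference quotients and $|c_1|\le K$. This equation is uniquely solvable for every datum. We claim that it preserves positivity. Granting this, let $\bar w$ be its solution with datum $|w_0|$. By linearity $|w|\le\bar w$, and
$$\E\bar w(t)\le S(t)\E|w_0|+K\int_0^tS(t-r)\E\bar w(r)\,dr.$$
Iterating this inequality proves the lemma.

To prove the claim, let $w_0\ge0$. Put $\varphi_n:=n^d\varphi(n\,\cdot)$ and $W_n(t,x):=W(t)\varphi_n(x-\cdot)$. This is a Brownian motion with variance $\lesssim n^\beta t$. Let $[t]$ be the largest multiple of $n^{-2}$ not exceeding $t$. Define $w_n$ by $w_n(0)=w_0$ and the following rule. Between multiples of $n^{-2}$, solve $dw_n=c_1w_n\,dt+c_2w_n\,dW_n(t,x)$ for each $x$ separately. At each positive multiple of $n^{-2}$, apply $S(n^{-2})$. Both operations preserve positivity.

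Since $\beta<2$, we have $\|w_n(t,x)-w_n([t],x)\|_2\le o(1)\|w_n([t],x)\|_2$, uniformly in $(t,x)$. Moreover,
\begin{align*}
w_n([t],x)=S([t])w_0(x)&+\int_0^{[t]}S([t]-[r])(c_1w_n)(r)(x)\,dr\\
&+\int_0^{[t]}\!\!\int\varphi_n*\big(p_{[t]-[r]}(x,\cdot)(c_2w_n)(r)\big)(y)\,W(dr,dy).
\end{align*}
Here $[t]-[r]\ge\frac12(t-r)$. Convolution with $\varphi_n$ is a contraction on $H$ and tends strongly to the identity. Lemma \ref{l.kernel} and the singular Gronwall lemma give $\sup_n\tn{w_n}<\infty$. If $w_n$ is replaced by the solution $w$ of \eqref{eq:lin} on the right-hand side, then that side tends to $w(t,x)$ in $L^2(\Omega)$, by dominated convergence. By Fatou's lemma, the bounded function
$$\mathcal E(t):=\sup_{0<r\le t}\ \sup_x\ \limsup_{n\to\infty}\|w_n(r,x)-w(r,x)\|_2$$
therefore satisfies
\begin{equation}\label{eq:gronwall}
\mathcal E(t)^2\le C'\int_0^t(t-r)^{\alpha-1}\mathcal E(r)^2\,dr,
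\end{equation}
with $C'$ depending on the bound for $c_2$. Hence $\mathcal E=0$ and $w\ge0$.
\end{proof}

\section{Continuous dependence on the coefficients}\label{s.dep}

In this section we assume (A), (W), (F) and (G) with $\gamma>\gamma_*$. We first fix some exponents. Choose $\theta>1$, $\zeta\in(0,1]$ and $\mu\in(0,2\alpha)$ with $\mu\le d-\beta$ such that
\begin{equation}\label{eq:exponents}
\alpha\zeta<\alpha\gamma+\tfrac12\mu,\qquad 2\theta(1-\zeta)<\alpha(1+\gamma-\zeta).
\end{equation}
If $d\ge2$, we take $\zeta=1$ and $\mu\in(2\alpha(1-\gamma),2\alpha)$, and $\theta>1$ is arbitrary. If $d=1$, we take $\mu=1-\beta=2\alpha-1$. The condition $\gamma>\gamma_*$ then says that $\gamma':=\gamma+\mu/(2\alpha)>\frac34$. If $\gamma'>1$, take $\zeta=1$. Otherwise take $\zeta<\gamma'$ close to $\gamma'$ and $\theta$ close to $1$. This works because, in the limit, the second inequality in \eqref{eq:exponents} becomes $2(1-\gamma')<\frac12$.

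By \eqref{eq:exponents} there is $\varepsilon\in(0,\frac12)$ such that
\begin{align*}
\kappa_1&:=\tfrac12\alpha(\gamma-\zeta)+\tfrac12(\tfrac12-\varepsilon)\mu>0,\\
\kappa_2&:=\tfrac12\alpha-\tfrac14\mu+\kappa_1-\theta(1-\zeta)>0.
\end{align*}
Finally put
$$\kappa:=\tfrac12\min\{\kappa_2,\tfrac12\alpha\gamma\},\qquad\lambda:=\frac{\theta-1}{\theta-\alpha/2}.$$

\begin{thm}\label{thm:pert}
For every datum $\xi$ at time $0$ there is a unique mild solution $u$ with $u(0)=\xi$. If $\tilde u$ is a perturbed solution on $[0,T]$ with defects $(b,\rho)$, then
\begin{equation}\label{eq:pert}
\sup_{t,x}\E|u(t,x)-\tilde u(t,x)|\lesssim\sup_x\E|\xi(x)-\tilde u(0,x)|+\tn{b}+\tn{\rho}+\tn{\rho}^\lambda.
\end{equation}
\end{thm}

The main work is to prove \eqref{eq:pert} for Lipschitz continuous $g$, with a constant that does not involve $\Lip(g)$. Until the proof of Theorem \ref{thm:pert} at the end of this section, we therefore assume that $g$ satisfies (G) and is also Lipschitz continuous.

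Let $0<h\le\min\{1,T\}$. An \emph{$h$-weight} is an $h$-slow function $m$ with $m\ge h^\theta$. An $h$-weight is a $\tau$-weight for every $\tau\le h$. Time intervals are tacitly intersected with $[0,T]$. Consider the following statement.

\medskip
\noindent$(\mathrm S_h)$ \emph{Let $m$ be an $h$-weight. Let $u$ be a perturbed solution with defects $(b,\rho)$ and let $v$ be a mild solution, both starting at the same time $s$. Suppose that
$$u(s)-v(s)\preceq m,\qquad h\,b(t)\preceq m,\qquad h^{\alpha/2}\rho(t)\preceq m$$
for $t\in[s,s+h]$. Then
$$Z:=S*\big(f(u)-f(v)\big)+S\diamond\big(g(u)-g(v)\big)$$
satisfies $Z(t)\preceq h^\kappa m$ for $t\in[s,s+h]$.}
\medskip

In this situation
\begin{equation}\label{eq:diff}
u-v=S(\cdot-s)(u(s)-v(s))+S*b+S\diamond\rho+Z.
\end{equation}
By Lemma \ref{l.kernel} and \eqref{eq:conv}, the statement $(\mathrm S_h)$ thus implies
\begin{equation}\label{eq:stab}
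u(t)-v(t)\preceq Cm,\qquad t\in[s,s+h].
\end{equation}

\begin{prop}\label{p.short}
There is $h_0>0$, independent of $\Lip(g)$, such that $(\mathrm S_h)$ holds for all $h\le h_0$.
\end{prop}

The proposition is proved by induction on the scale $h$. The induction step uses three lemmas. The first one adds up local errors.

\begin{lem}\label{l.sum}
Assume $(\mathrm S_h)$ and let $m$ be a bounded $h$-weight. Let $u$ be a perturbed solution whose defects satisfy $h\,b(r)\preceq m$ and $h^{\alpha/2}\rho(r)\preceq m$ for $r\in[s,t]$. Then
$$\E|u(t,x)-\Phi_{s,t}u(s)(x)|\lesssim\Big(1+\frac{t-s}{h}\Big)\sup_{0\le r\le t-s}S(r)m(x).$$
\end{lem}

\begin{proof}
Choose $s=r_0<\dots<r_n=t$ with mesh at most $h$ and $n\le1+(t-s)/h$. Then
$$u(t)-\Phi_{s,t}u(s)=\sum_{i=1}^{n}\Big(\Phi_{r_i,t}u(r_i)-\Phi_{r_i,t}\Phi_{r_{i-1},r_i}u(r_{i-1})\Big).$$
By \eqref{eq:stab}, $u(r_i)-\Phi_{r_{i-1},r_i}u(r_{i-1})\preceq Cm$. Now apply Lemma \ref{l.L1} to each term.
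\end{proof}

The second lemma shows that distant noise has little influence over short times.

\begin{lem}\label{l.local}
Let $t=s+\tau\le T$ with $0<\tau\le1$, and assume $(\mathrm S_h)$ for all $h\le\tau$. Let $R=\tau^{1/2-\varepsilon}$ and $y\in\R^d$. Let $v$ be a mild solution starting at time $s$, and let $v^y$ solve the equation with the same datum and with noise coefficient $\one_{B(y,R)}(x)\,g(\cdot)$. Then
$$\|g(v(t,y))-g(v^y(t,y))\|_2\lesssim\tau^{2\theta}.$$
\end{lem}

\begin{proof}
The field $v^y$ exists by Picard iteration. It is a perturbed solution with $b=0$ and $|\rho|\le K\one_{\R^d\setminus B(y,R)}$. Put $N:=4\theta/(\gamma(\theta-1))$ and $h:=\tau^N\le\tau$. Then Lemma \ref{l.sum} applies with the $h$-weight
$$m(x):=h^\theta+K\min\big\{1,e^{(|x-y|-R)/\sqrt h}\big\}\le h^\theta+Ke^{(|x-y|-R)/\sqrt\tau}.$$
It gives
$$\E|v(t,y)-v^y(t,y)|\lesssim\tau^{-N}\big(\tau^{N\theta}+\exp(-\tau^{-\varepsilon})\big)\lesssim\tau^{4\theta/\gamma}.$$
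Since $|g(r)-g(r')|^2\le K^2|r-r'|^\gamma$, the result follows from Jensen's inequality.
\end{proof}

The third lemma is a smoothing estimate for conditional expectations. It is the only place where the lower bound on $g$ and property (N3) are used.

\begin{lem}\label{l.feller}
There is $h_1\in(0,1]$, independent of $\Lip(g)$, with the following property. Let $t=s+\tau\le T$ with $0<\tau\le h_1$, and assume $(\mathrm S_h)$ for all $h\le\tau$. Let $\sqrt\tau\le R\le1$, let $m$ be a $\tau$-weight, and let $\xi,\eta$ be data at time $s$ with $\xi-\eta\preceq m$. Then for all $y\in\R^d$,
$$\Big\|\E\Big(g(\Phi_{s,t}\xi(y))-g(\Phi_{s,t}\eta(y))\,\Big|\,\G_s^R\Big)\Big\|_2\lesssim\tau^{-\alpha(1-\gamma)/2}m(y).$$
\end{lem}

\begin{proof}
{\it Step 1} -- Reduction to bounded test functions.

It suffices to prove that every bounded Lipschitz function $\phi:\R\to\R$ satisfies
\begin{equation}\label{eq:feller}
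\Big\|\E\Big(\phi(\Phi_{s,t}\xi(y))-\phi(\Phi_{s,t}\eta(y))\,\Big|\,\G_s^R\Big)\Big\|_2\lesssim\|\phi\|_\infty\,\tau^{-\alpha/2}m(y).
\end{equation}
Indeed, let $g_\ell$ be the mollification of $g$ at scale $\ell=\tau^{\alpha/2}$. Then $\Lip(g_\ell)\lesssim\ell^{\gamma-1}$ and $\|g-g_\ell\|_\infty\le K\ell^\gamma$. The lemma follows by applying \eqref{eq:stab} to estimate the contribution of $g_\ell$, and \eqref{eq:feller} to $\phi=g-g_\ell$.

\medskip
{\it Step 2} -- The iteration.

Let $\delta\in(0,\frac12)$ be a small constant, to be chosen below. For $j\ge0$ put
$$\sigma_j:=(1-\delta)^j\tau,\qquad s_j:=t-\sigma_j,\qquad m_j(x):=(1-\delta)^jm(y)\,e^{|x-y|/\sqrt{\sigma_j}}.$$
Since $\theta>1$, the function $m_j$ is a $\sigma_j$-weight. Also $m\le m_0$. Let $v:=\Phi_{s,\cdot}\xi$. Starting from $\eta_0:=\eta$, we shall construct data $\eta_j$ at the times $s_j$ such that
\begin{equation}\label{eq:close}
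v(s_j)-\eta_j\preceq m_j
\end{equation}
and
\begin{equation}\label{eq:cost}
\Big\|\E\Big(\phi(\Phi_{s_j,t}\eta_j(y))-\phi(\Phi_{s_{j+1},t}\eta_{j+1}(y))\,\Big|\,\G_{s_j}^R\Big)\Big\|_2\lesssim\|\phi\|_\infty\,\sigma_j^{-\alpha/2}m_j(y).
\end{equation}
These two estimates imply \eqref{eq:feller}. By \eqref{eq:close} and \eqref{eq:stab}, $\Phi_{s_j,t}\eta_j(y)\to v(t,y)$ in $L^2(\Omega)$. We have $\G_s^R\subseteq\G^R_{s_j}$, and the right-hand sides of \eqref{eq:cost} form a geometric sequence with ratio $(1-\delta)^{1-\alpha/2}<1$. So it remains to carry out the construction.

\medskip
{\it Step 3} -- Construction of $\eta_{j+1}$ and proof of \eqref{eq:close}.

Assume \eqref{eq:close} for $j$. Write $\sigma:=\sigma_j$ and $r_0:=\delta\sqrt\sigma$, and note that $r_0\le R$ and $s_{j+1}-s_j=\delta\sigma\ge r_0^2$. Let $L\ge1$ be a large constant. In this step the constants $C$ depend neither on $\delta$ nor on $L$. Let $\chi$ be the indicator function of $B(y,(L+1)\sqrt\sigma)$, and put
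$$\bar w:=S(\delta\sigma)\big(v(s_j)-\eta_j\big),\qquad\psi:=\frac{\chi\bar w}{Kr_0^2},\qquad I:=(s_{j+1}-r_0^2,\,s_{j+1}].$$
By Lemma \ref{l.kernel}, $\bar w\preceq(1+C\sqrt\delta)\,m_j$.

Let $Q$ be as in (N3). Let $\tilde u$ solve the equation with datum $\eta_j$ at time $s_j$ and with the additional drift
$$b:=\one_I\,g(\tilde u)\,Q\psi.$$
The function $Q\psi$ is $\F_{s_j}$-measurable and almost surely bounded in $x$. Hence $\tilde u$ is obtained by Picard iteration on the events $\{\|Q\psi\|_\infty\le n\}$. It is a perturbed solution with defects $(b,0)$. We define $\eta_{j+1}:=\tilde u(s_{j+1})$, so that $\tilde u(t)=\Phi_{s_{j+1},t}\eta_{j+1}$.

We have $\sigma b\preceq C\delta^{-2}m_j$. Applying $(\mathrm S_\sigma)$ to the pair $\tilde u,v$ with the weight $C\delta^{-2}m_j$, we obtain $Z(s_{j+1})\preceq C\delta^{-2}\sigma^\kappa m_j$. By \eqref{eq:diff},
\begin{equation}\label{eq:step}
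\eta_{j+1}(x)-v(s_{j+1},x)=-(1-\bar g(x))\,\bar w(x)+Y(x)+Z(s_{j+1},x),
\end{equation}
where
\begin{align*}
\bar g(x)&:=\frac1{Kr_0^2}\int_0^{r_0^2}\!\!\int p_r(x,z)\,g(\tilde u(s_{j+1}-r,z))\,dz\,dr,\\
Y(x)&:=\frac1{Kr_0^2}\int_0^{r_0^2}\!\!\int p_r(x,z)\,g(\tilde u(s_{j+1}-r,z))\big(Q(\chi\bar w)(z)-\bar w(x)\big)\,dz\,dr.
\end{align*}
By (G), $K^{-2}\le\bar g\le1$. Clearly $Y\preceq Cm_j$.

Suppose that $|x-y|\le L\sqrt\sigma$. Then for all $z'$,
$$\|(\chi\bar w)(z')-\bar w(x)\|_2\le C\Big(\frac{|z'-x|}{\sqrt{\delta\sigma}}\Big)^\nu e^{|z'-x|/\sqrt\sigma}\,m_j(x).$$
If $\chi(z')=1$, this follows from Lemma \ref{l.kernel}(1). If $\chi(z')=0$, it holds because $|z'-x|\ge\sqrt\sigma$. In the definition of $Y(x)$, the point $z'$ lies within distance $r_0$ of $z$, and $r\le r_0^2$. Hence \eqref{eq:gauss} gives
$$\|Y(x)\|_2\le C\big(r_0/\sqrt{\delta\sigma}\big)^\nu m_j(x)=C\delta^{\nu/2}m_j(x).$$
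The $L^2(\Omega)$-norm of \eqref{eq:step} is therefore at most
$$\big(1-K^{-2}+C\delta^{\nu/2}+C\delta^{-2}h_1^\kappa\big)\,m_j(x).$$
Choose $\delta$ with $C\delta^{\nu/2}+2\delta\le K^{-2}$, and then $h_1$ with $C\delta^{-2}h_1^\kappa\le\delta$. The last expression is then at most $(1-\delta)m_j(x)\le m_{j+1}(x)$.

Suppose next that $|x-y|>L\sqrt\sigma$. The norm of \eqref{eq:step} is at most $Cm_j(x)$, while $m_{j+1}(x)\ge\frac12e^{\delta L/2}m_j(x)$. Choosing $L$ large enough, we obtain \eqref{eq:close} for $j+1$. The constants $\delta,h_1,L$ are now fixed, and they depend neither on $j$ nor on $\Lip(g)$.

\medskip
{\it Step 4} -- Proof of \eqref{eq:cost}.

Let $V\in U_R$ be associated with $\psi$ by (N3). It is $\F_{s_j}$-measurable, and $\tilde u$ solves the unperturbed equation driven by
$$\widehat W(r):=\widetilde W(r)+\int_0^r\one_I(r')\,dr'\;[V,\cdot\,]_U.$$
Put
$$\Theta:=r_0\|V\|_U,\qquad\mathcal D:=\exp\Big(-\int_IV\,d\widetilde W-\tfrac12\Theta^2\Big).$$
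By (N1), conditionally on $\G^R_{s_j}$ the variable $\int_IV\,d\widetilde W$ is centred Gaussian with variance $\Theta^2$. It follows that
$$\E(\mathcal D\,|\,\G^R_{s_j})=1,\qquad\E\big(|\mathcal D-1|\,\big|\,\G^R_{s_j}\big)\le\Theta.$$
The measure $\mathcal D\cdot\P$ agrees with $\P$ on $\F_{s_j}$, and by Girsanov's theorem $\widehat W$ is a cylindrical Brownian motion under it. The processes $\widehat W$ and $\widetilde W$ agree on $U_R^\perp$. Since $g$ is Lipschitz continuous, the solution is a measurable function of the datum and the noise. Consequently,
$$\E\big(\phi(\Phi_{s_j,t}\eta_j(y))\,\big|\,\G^R_{s_j}\big)=\E\big(\phi(\tilde u(t,y))\,\mathcal D\,\big|\,\G^R_{s_j}\big).$$
The left-hand side of \eqref{eq:cost} is thus at most $\|\phi\|_\infty\|\Theta\|_2$. Finally, by (N3),
$$\E\Theta^2\lesssim r_0^{\beta-d-2}\,\E\|\chi\bar w\|_{L^2(\R^d)}^2\lesssim\sigma^{(\beta-d-2)/2}\sigma^{d/2}m_j(y)^2=\sigma^{-\alpha}m_j(y)^2.$$
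This proves \eqref{eq:cost}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.short}]
Let $h\le h_0$, where $h_0\le\min\{h_1,T\}$ will be chosen at the end. Let $u,v,m$ be as in $(\mathrm S_h)$, and let $M$ be the least constant such that $Z(t)\preceq Mm$ for all $t\in[s,s+h]$. It is finite, because $f$ and $g$ are bounded and $m\ge h^\theta$. By \eqref{eq:diff},
$$u(t)-v(t)\preceq m':=C(1+M)\,m,\qquad t\in[s,s+h],$$
with $C\ge1$. By (F) and \eqref{eq:conv}, the first term of $Z$ is $\preceq Chm'$.

\medskip
{\it Step 1} -- Very small scales.

By \eqref{eq:conv}, $M\lesssim(h+h^{\alpha/2}\Lip(g))(1+M)$. As $\kappa<\alpha/2$, this proves $(\mathrm S_h)$ for all $h$ below a threshold that depends on $\Lip(g)$. It therefore suffices to prove $(\mathrm S_h)$ under the assumption that $(\mathrm S_\tau)$ holds for all $\tau\le h/2$. We assume this from now on.

\medskip
{\it Step 2} -- Decomposition into scales.

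Fix $t\in(s,s+h]$ and put $\Sigma(t):=g(u(t))-g(v(t))$. For $k\ge0$ let
$$\tau_k:=2^{-k-1}(t-s),\quad t_k:=t-\tau_k,\quad R_k:=\tau_k^{1/2-\varepsilon},\quad\G_k:=\G_{t_k}^{R_k}.$$
The $\sigma$-algebras $\G_k$ increase with $k$. Let $u_k:=\Phi_{t_k,\cdot}u(t_k)$, and define
$$X_k:=g(u_k(t))-g(v(t)),\qquad Y_k:=g\big(S(\tau_k)u(t_k)\big)-g\big(S(\tau_k)v(t_k)\big).$$
Then $Y_k(y)$ is $\G_k$-measurable. By \eqref{eq:conv} and (G),
\begin{equation}\label{eq:crude}
X_k-Y_k\preceq C\tau_k^{\alpha\gamma/2},
\end{equation}
and $Y_k(y)\to\Sigma(t,y)$ in $L^2(\Omega)$, uniformly in $y$. Hence $\E(X_k|\G_k)\to\Sigma(t)$ in the same sense, and
\begin{equation}\label{eq:decomp}
\Sigma(t)=\E(X_0|\G_0)+\sum_{k\ge0}E_k+\sum_{k\ge0}D_k,
\end{equation}
where
$$E_k:=\E(X_{k+1}-X_k\,|\,\G_{k+1}),\qquad D_k:=\E(X_k|\G_{k+1})-\E(X_k|\G_k).$$

By Lemma \ref{l.feller},
\begin{equation}\label{eq:first}
\E(X_0|\G_0)\preceq C(t-s)^{-\alpha(1-\gamma)/2}\,m'.
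\end{equation}

The function $(\tau_k/h)^{\alpha/2}m$ is a $\tau_k$-weight, and it dominates $\tau_kb$ and $\tau_k^{\alpha/2}\rho$. So $(\mathrm S_{\tau_k})$ and \eqref{eq:stab} give
\begin{equation}\label{eq:restart}
u(t_{k+1})-u_k(t_{k+1})\preceq C(\tau_k/h)^{\alpha/2}m.
\end{equation}
From time $t_{k+1}$ on, $u_{k+1}$ and $u_k$ are the mild solutions with these two data. Lemma \ref{l.feller} yields $E_k\preceq C\tau_k^{\alpha\gamma/2}h^{-\alpha/2}m$. Therefore
\begin{equation}\label{eq:second}
\sum_{k\ge0}\|E_k(y)\|_2\lesssim h^{-\alpha(1-\gamma)/2}m(y).
\end{equation}

By \eqref{eq:restart} we also have $u_k(t_{k+1})-v(t_{k+1})\preceq Cm'$. Lemma \ref{l.feller} then gives
$$\|D_k(y)\|_2\le\|\E(X_k(y)|\G_{k+1})\|_2\lesssim\tau_k^{-\alpha(1-\gamma)/2}m'(y).$$
On the other hand, \eqref{eq:crude} gives $\|D_k(y)\|_2\lesssim\tau_k^{\alpha\gamma/2}$. We interpolate between these bounds with exponents $\zeta$ and $1-\zeta$, and use $m'\ge h^\theta$. The result is
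\begin{equation}\label{eq:third}
D_k\preceq C\tau_k^{\alpha(\gamma-\zeta)/2}\,h^{-\theta(1-\zeta)}\,m'.
\end{equation}

\medskip
{\it Step 3} -- Decorrelation. We claim that
\begin{equation}\label{eq:decor}
|\E[D_k(y)D_k(y')]|\lesssim\tau_k^{2\theta}\le(\tau_k/h)^{2\theta}m(y)m(y')\qquad\text{if }|y-y'|>4R_k.
\end{equation}

Let $X_k^y$ and $D_k^y$ be defined like $X_k(y)$ and $D_k(y)$, but with $u_k$ and $v$ replaced on $[t_k,t]$ by their localized versions from Lemma \ref{l.local}. That lemma gives $\|D_k(y)-D_k^y\|_2\lesssim\tau_k^{2\theta}$, and all these variables are bounded by $2K$. So it is enough to show that $\E[D_k^yD_k^{y'}]=0$.

Let $\cN_y$ be generated by the increments of $\widetilde W$ over $[t_k,t]$ in the directions of $L^2(B(y,2R_k)\times(0,R_k))$. By (N2) and Picard iteration, $X_k^y$ is measurable with respect to $\G_k\vee\cN_y$. Write $\cN_y=\cN_y'\vee\cN_y''$. Here $\cN_y''$ is generated by the increments over $[t_{k+1},t]$ in the directions of $L^2(B(y,2R_k)\times(0,R_{k+1}))$, and $\cN'_y$ is generated by the complementary increments. Then $\G_k\vee\cN_y'\subseteq\G_{k+1}$, and $\cN_y''$ is independent of $\G_{k+1}$ by (N1). Consequently,
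$$\E(X_k^y|\G_{k+1})=\E(X_k^y|\G_k\vee\cN_y').$$
Thus $D_k^y$ is measurable with respect to $\G_k\vee\cN_y$, and $\E(D_k^y|\G_k)=0$. If $|y-y'|>4R_k$, then $\G_k$, $\cN_y$ and $\cN_{y'}$ are independent. Hence $D_k^y$ and $D_k^{y'}$ are conditionally independent given $\G_k$, and \eqref{eq:decor} follows.

\medskip
{\it Step 4} -- Conclusion.

Let $0<r\le h$. We apply Lemma \ref{l.kernel}(2) to each term of \eqref{eq:decomp}, using \eqref{eq:first}, \eqref{eq:second}, \eqref{eq:third} and \eqref{eq:decor}. We have
$$\sum_k\tau_k^{\alpha(\gamma-\zeta)/2}R_k^{\mu/2}=\sum_k\tau_k^{\kappa_1}\lesssim h^{\kappa_1},\qquad\sum_k(\tau_k/h)^\theta\lesssim1,$$
and $t-s\le h\le1$. Therefore
$$N_{r,x}(\Sigma(t))\lesssim r^{(\alpha-1)/2}\Big((t-s)^{-\alpha(1-\gamma)/2}+r^{-\mu/4}h^{\kappa_1-\theta(1-\zeta)}\Big)\,m'(x).$$
Let $t'\in(s,s+h]$. We take $r=t'-t$, square, and integrate over $t\in(s,t')$. The integrals converge because $\alpha(1-\gamma)<1$ and $\mu<2\alpha$. By \eqref{eq:ito},
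$$S\diamond\Sigma(t')\preceq C\big(h^{\alpha\gamma/2}+h^{\kappa_2}\big)\,m'.$$
Adding the first term of $Z$, we arrive at
$$M\le Ch^{2\kappa}(1+M),$$
where $C$ does not depend on $\Lip(g)$. If $h_0$ is chosen so that $Ch_0^\kappa\le\frac12$, then $M\le h^\kappa$. This is $(\mathrm S_h)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pert}]
Suppose first that $g$ is Lipschitz continuous, and let $h\le h_0$. By Proposition \ref{p.short} we may apply Lemma \ref{l.sum} to $\tilde u$ with the constant weight $m=h^\theta+h\tn{b}+h^{\alpha/2}\tn{\rho}$. Together with Lemma \ref{l.L1}, this gives
$$\sup_{t,x}\E|u(t,x)-\tilde u(t,x)|\lesssim\sup_x\E|\xi(x)-\tilde u(0,x)|+h^{\theta-1}+\tn{b}+h^{\alpha/2-1}\tn{\rho}.$$
Take $h=\min\{h_0,\tn{\rho}^{1/(\theta-\alpha/2)}\}$, or let $h\downarrow0$ if $\rho=0$. This proves \eqref{eq:pert} with a constant independent of $\Lip(g)$.

Now let $g$ only satisfy (G). For $0<\ell\le1$, the mollification $g_\ell$ at scale $\ell$ is Lipschitz continuous and satisfies (G), and $\|g-g_\ell\|_\infty\le K\ell^\gamma$. Let $u_\ell$ be the mild solution with noise coefficient $g_\ell$ and datum $\xi$.

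For $\ell'\le\ell$, the field $u_{\ell'}$ is a perturbed solution for $g_\ell$, with $b=0$ and $|\rho|\le2K\ell^\gamma$. Hence $\E|u_\ell-u_{\ell'}|\lesssim\ell^{\gamma\lambda}$, uniformly in $(t,x)$. By \eqref{eq:holder}, the fields $u_\ell-S(\cdot)\xi$ are bounded in every $L^q(\Omega)$, uniformly in $(\ell,t,x)$. So $u_\ell$ converges in the norm $\tn{\cdot}$ to a field $u$. By (F), (G) and \eqref{eq:conv}, $u$ is a mild solution.

Finally, a perturbed solution $\tilde u$ for $g$ with defects $(b,\rho)$ is a perturbed solution for $g_\ell$ with defects $(b,\rho+(g-g_\ell)(\tilde u))$. We apply the Lipschitz case to $u_\ell$ and $\tilde u$, and let $\ell\downarrow0$. This gives \eqref{eq:pert}. Uniqueness is the special case $b=\rho=0$ and $\tilde u(0)=\xi$.
\end{proof}

\section{Applications}\label{s.appl}

\subsection{Approximating the coefficients}

\begin{proof}[Proof of Theorem \ref{thm:main}]
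(1) The solutions $u_\ell$ in the preceding proof are limits of Picard iterates, so they are adapted to the augmented filtration of $W$. The same is then true of $u$. In particular, $u$ is defined on the original probability space. A mild solution on that space remains one after the enlargement of Section \ref{s.prelim}, so uniqueness holds there too.

(2) The field $\tilde u$ is a perturbed solution with $b=(\tilde f-f)(\tilde u)$ and $\rho=(\tilde g-g)(\tilde u)$. Since $\|g-\tilde g\|_\infty\le K$, the estimate follows from \eqref{eq:pert}. If $d\ge2$, then $\theta$ is arbitrary, and $\lambda\to1$ as $\theta\to\infty$.

(3) Let $u_{n,\ell}$ and $u_\ell$ be the solutions in which $g_n$ and $g$ are replaced by their mollifications at scale $\ell$. The constant in (2) depends on the operator only through $K$. Hence
$$\E|u_n-u_{n,\ell}|+\E|u-u_\ell|\lesssim\ell^{\gamma\lambda},$$
uniformly in $(n,t,x)$.

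Fix $\ell$. The nonlinearities of the equations for $u_{n,\ell}$ are then uniformly Lipschitz continuous and converge pointwise. The heat kernels converge pointwise and satisfy \eqref{eq:gauss}. Insert $u_\ell$ into the right-hand side of the equation for $u_{n,\ell}$. By dominated convergence, the result tends to $u_\ell(t,x)$ in $L^2(\Omega)$ for $t>0$. As in the proof of Lemma \ref{l.L1}, the function
$$\mathcal E(t):=\sup_{0<r\le t}\ \sup_x\ \limsup_{n\to\infty}\|u_{n,\ell}(r,x)-u_\ell(r,x)\|_2$$
satisfies \eqref{eq:gronwall}, with a constant depending on $\ell$. So $\mathcal E=0$.

Letting $\ell\downarrow0$, we see that $u_n-S_n(\cdot)\xi_n\to u-S(\cdot)\xi$ in $L^1(\Omega)$ at every $(t,x)$. By \eqref{eq:holder} and Kolmogorov's criterion, this sequence is bounded in $L^q(\Omega;C^{\nu'/4}([0,T]\times D))$ for every $q<\infty$. The assertion follows by approximating $[0,T]\times D$ by finite nets.
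\end{proof}

\subsection{Discretizing time}

Let $N\ge1$, and let $\lfloor t\rfloor$ be the largest multiple of $T/N$ that is strictly less than $t$, with $\lfloor0\rfloor=0$. The exponential Euler approximation $u^N$ is defined recursively by
$$u^N=S(\cdot)\xi+S*f\big(u^N(\lfloor\cdot\rfloor)\big)+S\diamond g\big(u^N(\lfloor\cdot\rfloor)\big).$$

\begin{thm}\label{thm:euler}
Under the assumptions of Theorem \ref{thm:main}, let $\xi$ be bounded and H\"older continuous of order $\nu'<\min\{\nu,\alpha\}$. Then
$$\sup_{t,x}\E|u(t,x)-u^N(t,x)|\le C_\xi\,N^{-\lambda\gamma\nu'/2}.$$
In particular, if $\cA=\Delta$, $d\ge2$ and $\xi\in C_b^\alpha(\R^d)$, the scheme converges with every order less than $\gamma(2-\beta)/4$.
\end{thm}

\begin{proof}
By \eqref{eq:gauss}, $\|S(r)\xi-\xi\|_\infty\le C_\xi r^{\nu'/2}$. Together with \eqref{eq:holder}, this gives $\tn{u^N-u^N(\lfloor\cdot\rfloor)}\le C_\xi N^{-\nu'/2}$. Hence $u^N$ is a perturbed solution with $\tn{b}\le C_\xi N^{-\nu'/2}$ and $\tn{\rho}\le C_\xi N^{-\gamma\nu'/2}$, and Theorem \ref{thm:pert} applies. For the Laplacian one can take $\nu=1$.
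\end{proof}

\subsection{The role of the hypotheses}

\begin{rem}
The lower bound in (W) cannot be dropped. The kernel $\Lambda\equiv1$ satisfies the upper bound. For this noise, spatially constant solutions of \eqref{SPDE} with $f=0$ are solutions of the scalar equation $dX=g(X)\,dB$. By \cite{Bar}, for every $\gamma<\frac12$ there is a function $g$ satisfying (G) for which this equation lacks pathwise uniqueness.
\end{rem}

\begin{rem}
The exponent \eqref{eq:RS} is what the argument gives without Proposition \ref{p.short}. Compare a solution for $g$ with the solution for $g_\ell$, using time steps $h$ for which $h^{\alpha/2}\ell^{\gamma-1}$ is a small constant. The error per step is $\lesssim h^{\alpha/2}\ell^\gamma\lesssim\ell$. Summing as in Lemma \ref{l.sum} gives a total error of order $\ell/h$. This tends to zero with $\ell$ precisely when $\gamma>1-\alpha/2=(2+\beta)/4$. The effect of Proposition \ref{p.short} is that the step size no longer has to shrink with $\ell$.
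\end{rem}

\begin{rem}
The proof relies on the comparison principle, so it does not cover systems. It also gives no improvement for space-time white noise in dimension one, where the covariance is concentrated on the diagonal and \eqref{eq:decor} is of no use. Accordingly, $\gamma_*\to\frac34$ as $\beta\uparrow1$ when $d=1$.
\end{rem}

\end{document}
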